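\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{epigraph}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
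\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Conifold monodromies and noncontractible stability manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space of Bridgeland stability conditions on a smooth projective variety has long been expected to be contractible. It was recently shown that it can be disconnected. Here we show that, for threefolds, a component containing geometric stability conditions need not be simply connected, and can have higher homotopy groups of infinite rank.
\end{abstract}

\maketitle

\epigraph{\dots and a threefold cord is not quickly broken.}{Ecclesiastes 4:12}

\section{Introduction}

Let $X$ be a smooth complex projective variety, and $K_{num}(X)$ its numerical Grothendieck group. A stability condition on $X$ consists of a homomorphism $Z: K_{num}(X) \to \C$ and a slicing $\cP$ of $D^b(X)$, such that every nonzero $E \in \cP(t)$ satisfies
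$$Z(E) \in \R_{>0}\, e^{i\pi t} \qquad \text{and} \qquad \|E\| \le \mathrm{const} \cdot |Z(E)|.$$
Here $\|\cdot\|$ is any norm on $K_{num}(X)_\R$, and the inequality is called the support property. The stability conditions form a complex manifold $\Stab(X)$, with local coordinate $Z$ \cite{Bridgeland}. A stability condition is {\em geometric} if all skyscraper sheaves of points are stable of the same phase.

It is a folklore conjecture that stability manifolds are contractible; see e.g. the introductions of \cite{PSZ, Qiu-Woolf}. This is known for curves \cite{Bridgeland, Okada, Macri}, and for the component containing the geometric stability conditions on $\mathbb{P}^2$ \cite{Li-plane} or on a K3 surface of Picard rank one \cite{Bayer-Bridgeland}. Simple connectedness is of particular interest, since it is what allows groups of autoequivalences to be computed as fundamental groups \cite{Bridgeland-K3}.

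Nordskova recently showed that $\Stab(X)$ can have infinitely many components \cite{Nordskova}, and further disconnected examples were given by Ouchi and Yoshida \cite{Ouchi-Yoshida}. There remains the question whether each component is contractible, or at least each component containing geometric stability conditions. To my knowledge, no component with a nontrivial homotopy group was known. We show:

\begin{theorem} \label{main}
For every $n \ge 1$ there are a smooth projective threefold $X$, a connected component $\Sigma \subset \Stab(X)$ containing geometric stability conditions, and a map
$$\bigvee_{\mathbb{N}} S^n \to \Sigma$$
which is injective on all homotopy groups.
\end{theorem}

\begin{corollary}
There is such a $\Sigma$ whose fundamental group contains a free group of infinite rank. There is another for which $\pi_l(\Sigma)$ has infinite rank for every $l \ge 2$.
\end{corollary}
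\begin{proof}
Take $n = 1$ and $n = 2$. In the second case, recall that the rational homotopy groups of a wedge of $2$-spheres form a free graded Lie algebra on the spheres.
\end{proof}

\begin{remark}
It matters that we use the whole numerical lattice. If one is free to pass to a quotient lattice, there is a trivial example: on $D^b(\C)^{\oplus 3}$ with the lattice $\Z^3/(1,1,1)$, the stability manifold is $\{e^{w_1} + e^{w_2} + e^{w_3} = 0\} \subset \C^3$. Our task is to find this space inside the stability manifold of a variety, and to prevent its loops from being contracted elsewhere.
\end{remark}

One step of the construction, Lemma \ref{short}, uses a viewpoint found in \cite{Shende}. There, tensoring by a line bundle on a toric variety is realized as the monodromy of a family over the real Picard group. For a union of toric varieties, the global parameters are the compatible systems of local ones, and global monodromies are detected by restriction to the local pieces. A similar pattern appears here, with families of stability conditions in place of families of skeleta. Our local pieces are resolved conifolds.

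Let $A$ be an abelian threefold, and consider maps
\begin{equation} \label{setup}
X \xrightarrow{\ \rho\ } Y \xrightarrow{\ g\ } A, \qquad f := g \circ \rho,
\end{equation}
where $Y$ is a projective threefold with only ordinary double points, $g$ is finite, and $\rho$ is a projective small resolution. Write $C_1, \ldots, C_r$ for the exceptional curves. Let $V \subset \C^r$ be the span of the image of the restriction map $\Pic(X) \to \prod_j \Pic(C_j) = \Z^r$, and put
$$M := V \cap (\C^*)^r.$$
Let $\widetilde{M}$ be the component of $\exp^{-1}(M) \subset \C^r$ which contains the points $(\log (D \cdot C_j) + i\pi/2)_j$ for $D$ ample.

\begin{theorem} \label{factorization}
In the situation \eqref{setup}, there are a component $\Sigma \subset \Stab(X)$ containing geometric stability conditions, and continuous maps
$$\widetilde{M} \to \Sigma \to M$$
whose composition is homotopic to the covering map $\exp$.
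\end{theorem}

Informally, the monodromy around the $j$th coordinate hyperplane is the spherical twist in $\cO_{C_j}(-1)$. These twists commute, so our family of stability conditions closes up on an abelian cover of $M$. Relations among the classes of the $C_j$ can make this cover noncontractible. We obtain Theorem \ref{main} by importing such a relation from the toric threefold whose fan is the cone over a prism.

\begin{remark}
Several ingredients of the proof are adapted from elsewhere. Proposition \ref{finite} is an approximate version of the induction of t-structures in \cite{Polishchuk, MMS}. Control of the change of phases under tensoring by line bundles is also central to Li's existence theorem \cite{Li-existence}, which we do not use. Stability conditions near a locus where some objects become massless are studied in \cite{BPPW}. The use of $\Pic^0$ to confine Harder--Narasimhan factors to fibers is from \cite{FLZ}. For the principal component of a single conifold, the nonvanishing in Proposition \ref{nonvanishing} is due to Toda \cite{Toda}.
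\end{remark}

\begin{remark}
The map to an abelian variety is essential to our argument. In particular, we prove nothing about K3 surfaces or simply connected Calabi--Yau threefolds.
\end{remark}

\vspace{2mm} \noindent {\bf Conventions.}
All functors are derived, and $\cH^q$ denotes a cohomology sheaf. A t-structure is a pair of subcategories $(\cU, \cV)$ with $\cU[1] \subset \cU$ and $\Hom(\cU, \cV) = 0$, such that each $E$ sits in a triangle $U \to E \to V$ with $U \in \cU$ and $V \in \cV$. The distance $d(\cP, \cQ)$ between slicings is the infimum of those $\eta$ for which $\cQ(t) \subset \cP[t - \eta, t + \eta]$ for all $t$. We use the following facts about a stability condition $(Z, \cP)$ with the support property, for any lattice of finite rank \cite[Lem. 6.4, Thm. 7.1]{Bridgeland}.
\begin{enumerate}
\item[(B1)] If $(Z, \cQ)$ is a stability condition and $d(\cP, \cQ) < 1$, then $\cP = \cQ$.
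\item[(B2)] If $\eta < 1/8$ and $|Z'(E) - Z(E)| < \sin(\pi\eta) |Z(E)|$ for all semistable $E$, then there is a stability condition $(Z', \cP')$ with $d(\cP, \cP') < \eta$.
\end{enumerate}

\section{Line bundles as monodromies}

Let us recall the stability conditions on an abelian threefold \cite{Maciocia-Piyaratne, BMS}. Fix an ample divisor $H$ on $A$ and a positive even integer $\alpha$. Let $\Lambda_H$ be the image of $K_0(A)$ under $(H^{3-l} \ch_l)_{0 \le l \le 3}$. For $\beta \in \R$, put
$$y_l^\beta := \alpha^{3-l} H^{3-l} (e^{-\beta H} \ch)_l, \qquad Z_\beta := \left(\tfrac12 y_1^\beta - y_3^\beta\right) + i \left(y_2^\beta - \tfrac12 y_0^\beta\right).$$
We abbreviate $y_l = y_l^0$.

\begin{theorem} \label{bms} \cite[Thms. 1.1, 8.7, Prop. 8.10]{BMS}
The double tilts of $\mathrm{Coh}(A)$ associated to $(\alpha, \beta)$ are the hearts of a continuous path $(Z_\beta, \cP_\beta)$ of stability conditions, which have the support property for $\Lambda_H$. Every object semistable at $\beta = 0$ satisfies
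\begin{equation} \label{bg}
2(y_1^2 - 2 y_0 y_2) + 4 y_2^2 - 6 y_1 y_3 \ge 0.
\end{equation}
\end{theorem}

In the notation of loc. cit., we have taken $a = \alpha^2/2$, $b = 0$, $K = 2\alpha^2$, and multiplied the imaginary part of the central charge by $\alpha$. The following are immediate from the construction of the hearts. Every coherent sheaf lies in $\cP_\beta(-2, 1]$, and those of finite length lie in $\cP_\beta(1)$. Tensoring by $\Pic^0(A)$ preserves $\cP_\beta$. Finally, tensoring by $\cO(H)$ is the monodromy of the path:
$$\cP_{\beta + 1} = \cP_\beta \otimes \cO(H).$$
The benefit of this last description is that the path can be made short.

\begin{lemma} \label{short}
$d(\cP_0, \cP_0 \otimes \cO(H)) \to 0$ as $\alpha \to \infty$.
\end{lemma}
\begin{proof}
On the kernel of $Z_0$, the quadratic form \eqref{bg} is $-y_1^2 - 4y_2^2$, which is negative definite. So objects semistable at $\beta = 0$ satisfy $|y_l| \le c\, |Z_0|$, with $c$ independent of $\alpha$. Since $y_l^\beta = \sum_k \frac{1}{k!}(-\beta/\alpha)^k y_{l-k}$, they satisfy $|Z_\beta - Z_0| \le (c'/\alpha) |Z_0|$ for $\beta \in [0,1]$, with $c'$ again independent of $\alpha$.

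Fix $\eta < 1/8$. For large $\alpha$, (B2) and (B1) show that the continuous function $\beta \mapsto d(\cP_0, \cP_\beta)$ on $[0,1]$ takes no value in $[\eta, 1)$. It vanishes at $0$, so is less than $\eta$ at $1$.
\end{proof}

\begin{corollary} \label{almost exact}
Fix a coherent sheaf $G$ on $A$ and $\epsilon > 0$. For large $\alpha$ and all $t$,
$$G \otimes \cP_0(>t) \subset \cP_0(> t - \epsilon).$$
\end{corollary}
\begin{proof}
Resolve $G$ by sums of powers of $\cO(H)$. As $A$ is smooth, $G$ is a direct summand of any long enough brutal truncation of the resolution. This truncation is an iterated extension of finitely many objects $\cO(kH)[l]$ with $l \ge 0$. Apply Lemma \ref{short} to each.
\end{proof}

Until the last section, we work in the situation \eqref{setup} and set $\epsilon = 1/100$. We fix $\alpha$ so large that Corollary \ref{almost exact} holds for $G = g_* \cO_Y$, and that the distance in Lemma \ref{short} is less than $1/8$. We write $(Z_A, \cP_A)$ for $(Z_0, \cP_0)$. Note that $\re Z_A$ takes integer values, and that $Z_A$ of a point is $-1$.

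The {\em mass} $m(F)$ of $F \in D^b(A)$ is the sum of $|Z_A|$ over its Harder--Narasimhan factors. Mass is subadditive in triangles \cite{Ikeda}.

\begin{lemma} \label{mass}
There are constants $c$ and $c_k$ such that, for all $F \in D^b(A)$,
$$|\chi(F)| \le c\, m(F) \qquad \text{and} \qquad m(F \otimes \cO(kH)) \le c_k\, m(F).$$
\end{lemma}
\begin{proof}
By subadditivity we may take $F$ semistable, and by iteration $k = \pm 1$. The functionals $\chi = \ch_3$ and $Z_A(- \otimes \cO(\pm H))$ factor through $\Lambda_H$, so on $F$ they are bounded by a multiple of $|Z_A(F)|$. The phases of $F \otimes \cO(\pm H)$ lie in an interval of length $1/4$, so its mass is at most $2 |Z_A(F \otimes \cO(\pm H))|$.
\end{proof}

\section{Lifting t-structures}

We first lift from $A$ to $Y$. We allow supports, since we will need the same statement again in Section \ref{local}.

\begin{proposition} \label{finite}
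Let $h: B' \to B$ be a finite map of quasi-projective varieties, with $B$ smooth, and let $W \subset B$ be closed. Let $\cP$ be the slicing of a stability condition with the support property on $D^b_W(B)$. Suppose $h_* \cO_{B'} \otimes \cP(>t) \subset \cP(> t - \epsilon)$. Then $D^b_{h^{-1} W}(B')$ has a bounded t-structure $(\cU, \cV)$ with
$$\cV = h_*^{-1} \cP(\le t), \qquad h_*^{-1} \cP(>t) \subset \cU \subset h_*^{-1} \cP(> t - \epsilon).$$
\end{proposition}
\begin{proof}
As $B$ is smooth, the category of quasicoherent complexes supported on $W$ is the ind-completion of $D^b_W(B)$. Each t-structure $(\cP(>s), \cP(\le s))$ extends to a t-structure $(\widehat{\cP}(>s), \widehat{\cP}(\le s))$ there. Its truncations commute with filtered colimits, and its heart is the ind-completion of the original heart \cite{AGH}.

On quasicoherent complexes supported on $h^{-1}W$, take the t-structure whose aisle is generated under colimits and extensions by $h^* \cP(>t)$ \cite{AJS}. By adjunction, its co-aisle is $h_*^{-1} \widehat{\cP}(\le t)$. By the projection formula, $h_*$ carries its aisle into $\widehat{\cP}(> t - \epsilon)$. Let $E$ be bounded coherent, with truncation triangle $E' \to E \to E''$. We must show that $E'$ is bounded coherent, or equivalently that $h_* E'$ is.

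Since $h_* E'' \in \widehat{\cP}(\le t)$, we have $(h_* E')_{>t} = (h_* E)_{>t}$. It remains to treat $K = (h_* E')_{\le t}$. This lies in $\widehat{\cP}(t - \epsilon, t]$, so in the ind-completion of $\cB = \cP(t-1, t]$. By the long exact sequence, it is a subobject of $F = (h_* E)_{(t-1, t]} \in \cB$. Thus $K$ is a filtered union of subobjects of $F$ in $\cB$. After truncating these, we may assume they lie in $\cP(t - \epsilon, t]$. They are then strict subobjects of $F_{> t - \epsilon}$ in the quasi-abelian category $\cP(t - \epsilon, t]$, which has finite length by the support property. So the union stabilizes, and $K \in \cB$.

If $h_* E \in \cP(>t)$, then $h_* E''$ is an extension of $h_* E$ and $h_* E'[1]$, so lies in $\cP(>t) \cap \cP(\le t) = 0$. This gives the remaining inclusion, and boundedness follows.
\end{proof}

Applying this to $g$ and $\cP_A$, we get bounded t-structures $(\overline{\cU}_t, \overline{\cV}_t)$ on $D^b(Y)$ for all $t \in \R$.

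\vspace{2mm}

Next we lift from $Y$ to $X$. Put $S_j = \cO_{C_j}(-1)$. The normal bundle of $C_j$ is $\cO(-1)^{\oplus 2}$, so the $S_j$ are mutually orthogonal objects with
$$\Ext^*(S_j, S_j) = \C \oplus \C[-3], \qquad \Hom(E, S_j[q]) \cong \Hom(S_j, E[3-q])^*.$$
The fibers of $\rho$ have dimension at most one, so there are exact sequences
\begin{equation} \label{leray}
0 \to R^1\rho_* \cH^{q-1}(E) \to \cH^q(\rho_* E) \to R^0\rho_* \cH^q(E) \to 0.
\end{equation}
The coherent sheaves killed by $\rho_*$ are the direct sums of the $S_j$. Hence a complex with coherent cohomology is killed by $\rho_*$ exactly when its cohomology sheaves are such sums. Write $\cN \subset D^b(X)$ for the kernel of $\rho_*$. Then $\rho_*$ induces an equivalence $D^b(X)/\cN \cong D^b(Y)$. For these facts see \cite{Bodzenta-Bondal}.

Fix $\phi \in \R^r$. We think of $\phi_j$ as the phase of $S_j$. Let $\cN_{>t}$ and $\cN_{\le t}$ be the extension closures of the $S_j[q]$ with $\phi_j + q > t$ and $\phi_j + q \le t$ respectively. They form a t-structure on $\cN$.

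\begin{lemma} \label{approximation}
Each $E \in D^b(X)$ sits in triangles $N \to E \to E_1$ and $E_2 \to E \to N'$ with
$$N \in \cN_{>t}, \quad \Hom(\cN_{>t}, E_1) = 0, \qquad N' \in \cN_{\le t}, \quad \Hom(E_2, \cN_{\le t}) = 0.$$
If $\Hom(\cN_{> t + \epsilon}, E) = 0$, we may take $N$ to be a sum of objects $S_j[q]$ with $\phi_j + q \in (t, t + \epsilon]$.
\end{lemma}
\begin{proof}
By orthogonality we may treat one $j$ at a time. Let $q$ be maximal with $\Hom(S_j[q], E) \ne 0$. If $\phi_j + q > t$, replace $E$ by the cone of
$$\Hom(S_j[q], E) \otimes S_j[q] \to E.$$
Since $\Ext^1(S_j, S_j) = 0$, this cone receives no maps from $S_j[q']$ for $q' \ge q$. So the process terminates, giving the first triangle. Under the last hypothesis it takes at most one step for each $j$. The second triangle is constructed dually.
\end{proof}

\begin{proposition} \label{lift}
The following is a bounded t-structure on $D^b(X)$:
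\begin{align*}
\cU^\phi_t &= \{E \ : \ \rho_* E \in \overline{\cU}_t, \ \Hom(E, \cN_{\le t}) = 0\}, \\
\cV^\phi_t &= \{E \ : \ \rho_* E \in \overline{\cV}_t, \ \Hom(\cN_{>t}, E) = 0\}.
\end{align*}
\end{proposition}
\begin{proof}
A map from $\cU^\phi_t$ to $\cV^\phi_t$ vanishes in $D^b(Y)$, so factors through an object of $\cN$. The condition on the source makes it factor through $\cN_{>t}$, and the condition on the target makes it zero.

Given $E$, lift the truncation map $(\rho_* E)_{>t} \to \rho_* E$ to a map $E' \to E$. By the second triangle of Lemma \ref{approximation} we may arrange $E' \in \cU^\phi_t$. Apply the first triangle to the cone of $E' \to E$. This gives a map from $E$ to an object of $\cV^\phi_t$, whose fiber is an extension of $E'$ and an object of $\cN_{>t} \subset \cU^\phi_t$. Boundedness follows from boundedness on $Y$ and the finite dimensionality of $\Ext^*(S_j, E)$.
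\end{proof}

From the formula for $\cV^\phi_t$ we see that $\cU^\phi_t$ decreases with $t$, that $\cU^\phi_{t+1} = \cU^\phi_t[1]$, and that $f^* \Pic^0(A)$ preserves each of these t-structures. We also see that
\begin{equation} \label{nearby}
\cU^\phi_{t + \eta} \subset \cU^{\phi'}_t \subset \cU^\phi_{t - \eta} \qquad \text{whenever } \max_j |\phi_j - \phi'_j| \le \eta.
\end{equation}

\section{A mass estimate}

For the support property on $X$, we need to bound the numerical class of $E$ by the mass of $f_* E$. This is impossible in general, as $f_*$ kills the $S_j$. It becomes possible once $E$ is orthogonal to $\cN_{>t}$ on one side and to $\cN_{\le t}$ on the other.

\begin{proposition} \label{estimate}
For each $c > 0$ there is a constant $c'$ with the following property. Suppose $f_* E \in \cP_A[-c, c]$, and that for each $j$, the groups $\Hom(E, S_j[q])$ vanish outside three consecutive values of $q$ in $[-c, c]$. Then
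$$\|E\| \le c'\, m(f_* E).$$
Moreover, if $f_* E = 0$ then $E = 0$.
\end{proposition}
\begin{proof}
We write $\lesssim$ for an inequality up to a constant independent of $E$.

The complex $f_* E$ has cohomology in a range of degrees depending only on $c$. By \eqref{leray}, outside a slightly larger range the $\cH^q(E)$ are sums of the $S_j$. If the top cohomology sheaf of $E$ is such a sum, it gives a nonzero map to a shift of some $S_j$. If the bottom one is, it gives a nonzero map from one. So $E \in D^{[-a,a]}$ for an integer $a$ depending only on $c$. Put $b = a + 2$.

Consider the triangle of bounded above complexes
$$\rho^* \rho_* E \to E \to N.$$
We have $N \in D^{\le a + 1}$ and $\rho_* N = 0$, so $\cH^{-q}(N) = \bigoplus_j S_j^{\oplus e_{j,q}}$. We claim
\begin{equation} \label{growth}
e_{j,q} \le e_{j, q+2} \qquad \text{for all } j, q.
\end{equation}
By adjunction $\Ext^*(N, S_j) = \Ext^*(E, S_j)$. Say this is concentrated in degrees $q_0, q_0 + 1, q_0 + 2$. The spectral sequence $\Ext^p(\cH^{-q}(N), S_j) \Rightarrow \Ext^{p+q}(N, S_j)$ has only the columns $p = 0, 3$. The least $q$ with $e_{j,q} \ne 0$ contributes to the abutment, so $e_{j,q} = 0$ for $q < q_0$. For $q \ge q_0$, the cokernel of the differential
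$$\Hom(\cH^{-q-2}(N), S_j) \to \Ext^3(\cH^{-q}(N), S_j)$$
embeds in $\Ext^{q+3}(N, S_j) = 0$. This proves \eqref{growth}. If $f_* E = 0$, then $N = E$ is bounded, so \eqref{growth} forces $E = 0$.

Now fix a vector bundle $G$ on $X$ whose restrictions to the $C_j$ are ample. Finitely many such bundles span $K_{num}(X)_\Q$, so it suffices to show $|\chi(E \otimes G)| \lesssim m(f_* E)$. Put
$$F = f_*(\rho^* \rho_* E \otimes G) = g_*(\rho_* E \otimes \rho_* G).$$
For $q > a$ we have $\cH^{-q}(\rho^* \rho_* E) = \cH^{-q-1}(N)$, and each $f_*(S_j \otimes G)$ is a nonzero sheaf of finite length. Hence for $q > a$, the sheaf $\cH^{-q}(F)$ has finite length, at least $\sum_j e_{j, q+1}$. For the same reason, if we put $E' = \tau^{\ge -b} \rho^* \rho_* E$, then
$$\tau^{\ge -b} F = f_*(E' \otimes G).$$

Resolve $\rho_* G$ by sums of powers of the ample bundle $g^* \cO(H)$. Let $R$ be a brutal truncation, so long that $F' = g_*(\rho_* E \otimes R) \to F$ is an isomorphism on cohomology in degrees $\ge -b-2$. We can choose $R$ independently of $E$. Then $F'$ is an iterated extension of a fixed finite list of objects $f_* E \otimes \cO(kH)[l]$. By Lemma \ref{mass}, $m(F') \lesssim m(f_* E)$.

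Recall that sheaves lie in $\cP_A(-2,1]$, and those of finite length in $\cP_A(1)$. So $\tau^{\ge -b} F' \in \cP_A(\le b + 1)$. Since $\cH^{-b-1}(F')$ and $\cH^{-b-2}(F')$ have finite length, we also have $\tau^{< -b} F' \in \cP_A(> b + 1)$. Thus $\tau^{\ge -b} F = \tau^{\ge -b} F'$ is a Harder--Narasimhan truncation of $F'$, and
\begin{equation} \label{truncated}
m(\tau^{\ge -b} F) \le m(F') \lesssim m(f_* E).
\end{equation}

In the same way, $\cH^{-b}(F)[b]$ and $\cH^{-b+1}(F)[b-1]$ are the Harder--Narasimhan factors of $\tau^{\ge -b} F$ of phases $b+1$ and $b$. Their masses are their lengths. So \eqref{truncated} bounds $e_{j,b}$ and $e_{j,b+1}$, and then \eqref{growth} gives $e_{j,q} \lesssim m(f_* E)$ for all $q \le b + 1$. Finally,
$$[E] = [E'] + \sum_j \sum_{q = -a-1}^{b+1} (-1)^q e_{j,q} [S_j],$$
and $|\chi(E' \otimes G)| = |\chi(\tau^{\ge -b} F)| \lesssim m(f_* E)$ by Lemma \ref{mass} and \eqref{truncated}.
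\end{proof}

\section{From t-structures to stability conditions}

Our t-structures will be only approximately compatible with our central charges. The following variant of Bridgeland's deformation argument shows that this is enough.

Let $(\cU_t, \cV_t)_{t \in \R}$ be bounded t-structures on $D^b(X)$, with $\cU_t$ decreasing in $t$ and $\cU_{t+1} = \cU_t[1]$. We write $E_{>t}$ and $E_{\le t}$ for the truncations, and $\cD(s,t] = \cU_s \cap \cV_t$. Say that $Z: K_{num}(X) \to \C$ is {\em adapted} to the family if there is a constant $c$ such that, for all $t$ and all nonzero $E \in \cD(t, t + \epsilon]$, the number $Z(E)$ is nonzero, has phase in $[t - 2\epsilon, t + 2\epsilon]$, and satisfies $\|E\| \le c\, |Z(E)|$.

\begin{proposition} \label{straighten}
If $Z$ is adapted, there is a unique $(Z, \cQ) \in \Stab(X)$ with
$$\cQ(\theta) \subset \cD(\theta - \tfrac{1}{10}, \theta + \tfrac{1}{10}] \qquad \text{for all } \theta.$$
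\end{proposition}
\begin{proof}
By taking orthogonals, the displayed condition implies
\begin{equation} \label{sandwich}
\cU_t \subset \cQ(> t - \tfrac{1}{10}), \qquad \cV_t \subset \cQ(\le t + \tfrac{1}{10}).
\end{equation}
So uniqueness follows from (B1).

For existence, first cut objects into pieces of width $\epsilon$ to obtain:
\begin{itemize}
\item[$(*)$] If $t - s \le 3/4$, every nonzero $E \in \cD(s,t]$ has $Z(E) \ne 0$, with phase in $[s - 2\epsilon, t + 2\epsilon]$, and $\|E\| \le c'\, |Z(E)|$ for a fixed $c'$.
\end{itemize}
In particular, if a given object is written as an extension of two objects of such a $\cD(s,t]$, there are only finitely many possibilities for their classes.

Put $\delta = 3\epsilon$, and consider the abelian category $\cB = \cD(-\frac12, \frac12]$. By $(*)$, $\im Z$ is positive on nonzero objects of $\cD(\delta, \frac12]$ and negative on those of $\cD(-\frac12, -\delta]$. Let $\cT \subset \cB$ consist of the objects whose nonzero quotients all have $\im Z > 0$. Let $\cF \subset \cB$ consist of the objects whose subobjects all have $\im Z \le 0$. Then $\Hom(\cT, \cF) = 0$, and
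$$\cD(\delta, \tfrac12] \subset \cT \subset \cD(-\delta, \tfrac12], \qquad \cD(-\tfrac12, -\delta] \subset \cF \subset \cD(-\tfrac12, \delta].$$

We check that $(\cT, \cF)$ is a torsion pair. Fix $E \in \cB$. If a subobject $K \subset E$ lies in $\cU_{-\delta}$, then both $K$ and $E_{> -\delta}/K$ lie in $\cD(-\delta, \frac12]$. So such subobjects have finitely many classes, and by $(*)$ a proper inclusion between them changes the class. Any other subobject has $\im Z(K) < \im Z(K_{> -\delta})$. Hence $\im Z$ attains a maximum on the subobjects of $E$, and there is a maximizer $K$ which is minimal under inclusion. Then $K \in \cT$ and $E/K \in \cF$.

Let $\cC = \langle \cF[1], \cT \rangle$ be the tilted heart. A nonzero $E \in \cF$ with $\im Z(E) = 0$ must have $E_{\le -\delta} = 0$, so has $Z(E) > 0$ by $(*)$. Thus $Z$ is a stability function on $\cC$.

Fix $E \in \cC$, and consider subobjects $K \subset E$ of phase at least that of $E$. For these, $\im Z(K)$ is bounded, and $\re Z(K)$ is bounded above. Both $K_{>1/2}$ and $E_{>1/2}/K_{>1/2}$ lie in $\cF[1] \subset \cD(\frac12, 1 + \delta]$, so $K_{>1/2}$ has finitely many possible classes. The quotient $K_{\le 1/2} \in \cT$ has phase in $(0, \frac12 + 2\epsilon]$. So its central charge is bounded, and by $(*)$ it too has finitely many possible classes. Thus the $K$ have finitely many classes. This gives both chain conditions of \cite[Prop. 2.4]{Bridgeland}, hence Harder--Narasimhan filtrations and a slicing $\cQ$.

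For $u \in [\delta, 1 - \delta]$ and $E \in \cC$, the triangle $E_{>u} \to E \to E_{\le u}$ is a short exact sequence in $\cC$. Cutting again at $\frac12$ and using $(*)$, we see that $E_{>u}$ has phase $\ge u - 2\epsilon$ and $E_{\le u}$ has phase $\le u + 2\epsilon$, when they are nonzero. So if $E$ is semistable of phase $\theta$, then $E \in \cV_{\theta + \delta}$ provided $\theta \le 1 - 2\delta$, and $E \in \cU_{\theta - \delta}$ provided $\theta \ge 2\delta$. Since $\cC \subset \cD(-\delta, 1 + \delta]$, in all cases $E \in \cD(\theta - 3\delta, \theta + 3\delta]$. This gives the required inclusion, and with $(*)$ the support property.
\end{proof}

\section{Restriction to a conifold} \label{local}

Here we find the obstruction to contracting our spheres.

\begin{proposition} \label{nonvanishing}
If $(Z, \cQ) \in \Stab(X)$ is fixed by $f^* \Pic^0(A)$, then $Z(S_j) \ne 0$ for every $j$.
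\end{proposition}

Write $C = C_j$ and $S = S_j$. We first restrict the stability condition to the conifold.

\begin{lemma} \label{restriction}
For such a stability condition, the Harder--Narasimhan factors of any object of $D^b_C(X)$ lie in $D^b_C(X)$.
\end{lemma}
\begin{proof}
An object of $D^b(A)$ which is invariant under tensoring by $\Pic^0(A)$ has finite support. Indeed, its Fourier transform is translation invariant, so has homogeneous bundles as cohomology sheaves, and these are the transforms of sheaves of finite length \cite{Mukai}. Apply this to $f_*(E \otimes G)$ for a generator $G$ of $D^b(X)$. We find that any $E$ invariant under $f^* \Pic^0(A)$ is supported on finitely many fibers of $f$.

Objects of $D^b_C(X)$ are invariant, so by uniqueness their Harder--Narasimhan factors are too. The category of objects supported on finitely many fibers is an orthogonal direct sum over the connected components of fibers, and $C$ is one such component. The filtration splits accordingly. Summands of semistable objects are semistable, so the parts away from $C$ form a Harder--Narasimhan filtration of zero, and vanish.
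\end{proof}

\begin{proof}[Proof of Proposition \ref{nonvanishing}]
Suppose $Z(S) = 0$. The Grothendieck group of $D^b_C(X)$ is generated by $S$ and a point, so on this category $Z$ is a multiple of the Euler characteristic $\chi$. By Lemma \ref{restriction} the multiple is nonzero. Acting by $\C$, we may assume $Z = -\chi$ there. The restricted slicing then has only integer phases.

Choose a small affine neighborhood $U \subset Y$ of the node $\rho(C)$, and a general function $u$ on $U$ vanishing at the node. Its zero locus $h: X' \hookrightarrow \rho^{-1}(U)$ is the minimal resolution of an $A_1$ singularity. So $X'$ is a smooth surface with trivial canonical bundle, containing $C$ as a $(-2)$-curve. Tensoring by $h_* \cO_{X'}$ is taking the cone of $u$, which preserves $\cQ(> \frac12)$ on $D^b_C(X) = D^b_C(\rho^{-1}(U))$. By Proposition \ref{finite} with $t = \frac12$, the category $\cB = h_*^{-1} \cQ(1)$ is the heart of a bounded t-structure on $D^b_C(X')$.

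The function $\chi$ takes positive integer values on nonzero objects of $\cB$. So $\cB$ has finite length, and its simple objects form a basis of the Grothendieck group. Let $\ell$ denote the multiplicity along $C$. Then $(\ell, \chi)$ identifies this group with $\Z^2$, and the Euler pairing is $\chi(F, F') = 2 \ell(F) \ell(F')$. Thus there are two simple objects $F_1, F_2$. By Serre duality,
$$2 \ell(F_1) \ell(F_2) = - \dim \Ext^1(F_1, F_2).$$

If this number is zero, then $F_1$ and $F_2$ are completely orthogonal, and $D^b_C(X')$ splits as a direct sum. The indecomposable objects $\cO_C(-1)$ and $\cO_C$ have a nonzero map between them, so lie in the same summand. This is absurd, since their classes span $\Z^2$.

So $\ell(F_1)$ and $\ell(F_2)$ are nonzero, of opposite signs. But then
$$|\ell(F_1) \chi(F_2) - \ell(F_2) \chi(F_1)| \ge 2,$$
contradicting the fact that $F_1, F_2$ form a basis.
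\end{proof}

\section{Proof of Theorem \ref{factorization}}

For a line bundle $L$ we have $\chi(L \otimes S_j) = \deg L|_{C_j}$. So we may choose a linear map $z \mapsto W_z$ from $V$ to $\Hom(K_{num}(X), \C)$ with $W_z(S_j) = z_j$. For $w \in \widetilde{M}$, put
$$\phi = \im(w)/\pi, \qquad Z_w = Z_A \circ f_* + W_{\exp w}.$$
Thus $Z_w(S_j) = e^{w_j}$ has phase $\phi_j$.

\begin{lemma} \label{adapted}
For each $c \ge 0$ there is $\kappa(c) > 0$ such that $Z_w$ is adapted to $(\cU^\phi_t, \cV^\phi_t)$ whenever all $|\phi_j| \le c$ and all $|e^{w_j}| \le \kappa(c)$.
\end{lemma}
\begin{proof}
Let $E \in \cD(t, t + \epsilon]$ be nonzero. After shifting, we may assume $t \in [0,1]$. Take the triangle $N \to E \to E_1$ of Lemma \ref{approximation}, with $N$ a sum of objects $S_j[q]$ of phases in $(t, t + \epsilon]$.

We have $\Hom(\cN_{>t}, E_1) = 0$. Also $E_1 \in \cU^\phi_t$, so $\Hom(E_1, \cN_{\le t}) = 0$. By Serre duality, $\Hom(E_1, S_j[q])$ vanishes unless $t - \phi_j < q \le t - \phi_j + 3$. Moreover $f_* E_1 = f_* E \in \cP_A(t - \epsilon, t + \epsilon]$. By Proposition \ref{estimate}, either $E_1 = 0$, or $f_* E_1 \neq 0$ and
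$$\|E_1\| \le c'\, m(f_* E_1) \le 2c'\, |Z_A(f_* E_1)|,$$
with $c'$ depending only on $c$. So for small $\kappa(c)$ we have $|W_{\exp w}(E_1)| \le \sin(\pi\epsilon) |Z_A(f_* E_1)|$.

It follows that $E_1$, if nonzero, has nonzero $Z_w$ with phase in $[t - 2\epsilon, t + 2\epsilon]$, and has norm at most a fixed multiple of $|Z_w(E_1)|$. The same holds for each summand of $N$, with a constant depending on $w$. These central charges lie in a common narrow sector, so the same holds for their sum $Z_w(E)$.
\end{proof}

We may take $\kappa$ continuous. Let $\Omega \subset \widetilde{M}$ be the locus where $\max_j |e^{w_j}| \le \kappa(\max_j |\phi_j|)$. Translation along the real vector $(1, \ldots, 1)$ gives a deformation retraction of $\widetilde{M}$ onto $\Omega$. For $w \in \Omega$, Proposition \ref{straighten} provides a stability condition $\sigma_w = (Z_w, \cQ_w)$.

\begin{lemma}
The map $w \mapsto \sigma_w$ is continuous.
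\end{lemma}
\begin{proof}
Since $Z$ is a local coordinate on $\Stab(X)$, for $w'$ near $w$ there is a stability condition with central charge $Z_{w'}$, depending continuously on $w'$ and at distance less than $1/10$ from $\sigma_w$. By \eqref{nearby} and \eqref{sandwich}, also $d(\cQ_w, \cQ_{w'}) \le 3/10$ for $w'$ near $w$. By (B1), this stability condition is $\sigma_{w'}$.
\end{proof}

Let $\Sigma$ be the component containing the $\sigma_w$. Composing with the retraction gives our map $\widetilde{M} \to \Sigma$.

By the uniqueness in Proposition \ref{straighten}, each $\sigma_w$ is fixed by $f^* \Pic^0(A)$. An element of this group acts on $\Stab(X)$ preserving $Z$, so its fixed locus is open and closed. Hence all of $\Sigma$ is fixed. The formula $\chi(G \otimes S_j) = c_1(G) \cdot C_j$ shows that $(Z(S_j))_j \in V$ for every numerical $Z$. So Proposition \ref{nonvanishing} gives a continuous map
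$$\Sigma \to M, \qquad (Z, \cQ) \mapsto (Z(S_1), \ldots, Z(S_r)).$$
It sends $\sigma_w$ to $\exp(w)$, as required.

It remains to find a geometric stability condition in $\Sigma$. By the definition of $\widetilde{M}$, there is $w \in \Omega$ with all $\phi_j = \frac12$. For any $x \in X$ we have $f_* \cO_x \in \cP_A(1)$, and
$$\Hom(\cO_x, S_j[q]) = 0 \ \text{ for } q \le 0, \qquad \Hom(S_j[q], \cO_x) = 0 \ \text{ for } q \ge 1.$$
So $\cO_x \in \cD(t, 1]$ for all $t < 1$. By \eqref{sandwich}, its stable factors have phases in $[\frac{9}{10}, \frac{11}{10}]$, so lie in $\cD(\frac45, \frac65]$. This category contains no nonzero object of $\cN$. Hence each stable factor $F$ has $0 \ne f_* F \in \cP_A(\frac12, \frac32)$, and $\re Z_A(f_* F)$ is a negative integer. These integers sum to $-1$, so $\cO_x$ is stable. All the $\cO_x$ have the same central charge and have phase near $1$, so they have the same phase. $\square$

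\section{Proof of Theorem \ref{main}}

Put $k = n + 2$. Choose a smooth projective toric surface whose fan has $k$ rays, with primitive generators $v_j$ for $j \in \Z/k$ in cyclic order. Let $T_0$ be the toric threefold with maximal cones
\begin{gather*}
\langle (v_j, 0), (v_{j+1}, 0), (0,-1) \rangle, \qquad \langle (v_j, 1), (v_{j+1}, 1), (0,1) \rangle, \\
\langle (v_j, 0), (v_{j+1}, 0), (v_j, 1), (v_{j+1}, 1) \rangle.
\end{gather*}
Let $\psi$ be the piecewise linear function on the fan of the surface with all $\psi(v_j) = 1$. The function $(x,y) \mapsto \max(-y, 0, y - \psi(x))$ shows that $T_0$ is projective over the surface, hence projective. The cones of the first two kinds are smooth, and those of the third give $k$ ordinary double points.

Subdividing by generic heights on the rays gives a projective toric small resolution $T \to T_0$, with exceptional curves $\Gamma_j$. A toric divisor with coefficients $a_j$ on $(v_j, 0)$ and $b_j$ on $(v_j, 1)$ has degree
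$$\pm \big( (b_j - a_j) - (b_{j+1} - a_{j+1}) \big)$$
on $\Gamma_j$, where the sign depends only on which diagonal of the square was chosen. So the image of $H^2(T; \C) = \Pic(T)_\C$ in $\C^k$ is a hyperplane $\sum_j \pm z_j = 0$.

\begin{lemma} \label{example}
There are maps as in \eqref{setup}, and a map $X \to T$, with the following properties. Each exceptional curve of $X$ maps isomorphically to some $\Gamma_j$, each $\Gamma_j$ occurs, and $H^2(A \times T; \Q) \to H^2(X; \Q)$ is an isomorphism.
\end{lemma}
\begin{proof}
Take any abelian threefold $A$, and very ample line bundles $L_A$ on $A$ and $L$ on $T_0$. Let $Y \subset A \times T_0$ be cut out by three general sections of $L_A \boxtimes L^{3}$, and let $X \subset A \times T$ be its preimage. By Bertini, $Y$ is irreducible, and is smooth over the smooth locus of $T_0$. For each node $p \in T_0$, the three sections cut out a nonempty reduced finite subscheme of $A \times \{p\}$. At these points $Y \to T_0$ is \'etale. So $Y$ has ordinary double points, $X \to Y$ is a projective small resolution, and its exceptional curves have the form $\{a\} \times \Gamma_j$.

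To see that $Y \to A$ is finite, note that any four points of $T_0$ impose independent conditions on sections of $L^3$. So vanishing on a given positive dimensional subvariety imposes at least four conditions. Choosing the sections one at a time, we see that the triples with positive dimensional zero locus have codimension at least four in $H^0(T_0, L^3)^{\oplus 3}$. As $L_A$ is globally generated and $\dim A = 3$, a general choice avoids them over every point of $A$.

Finally, $X$ is obtained from $A \times T$ by three successive general hyperplane sections, for maps to projective space from smooth varieties of dimensions $6$, $5$ and $4$. Each of these maps is semismall, since its only positive dimensional fibers are curves, lying over a locus of codimension three in its image. For a semismall map from a smooth projective variety of dimension $d$, restriction to the preimage of a general hyperplane is an isomorphism on rational cohomology in degrees less than $d - 1$ \cite{Goresky-MacPherson, deCataldo-Migliorini}. This gives the assertion about $H^2$.
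\end{proof}

For this $X$, curves lying over the same $\Gamma_j$ give the same coordinate on $V$, and $V$ is the hyperplane found above. So
$$M \cong \Big\{ z \in (\C^*)^k : \sum \pm z_j = 0 \Big\}, \qquad \widetilde{M} \cong \Big\{ w \in \C^k : \sum \pm e^{w_j} = 0 \Big\}.$$
The space on the right is connected, because the meridians of the $k$ distinct hyperplanes $z_j = 0$ map to generators of the deck group $\Z^k$.

Now $M \cong \C^* \times M'$, where $M'$ is the complement of $n + 2$ hyperplanes in general position in $\mathbb{P}^n$. Correspondingly, $\widetilde{M}$ is the product of $\C$ with the maximal abelian cover of $M'$. By Hattori's theorem \cite{Hattori}, $M'$ is homotopy equivalent to the $n$-skeleton of the standard cell structure on $(S^1)^{n+1}$. So $\widetilde{M}$ is homotopy equivalent to the $n$-skeleton of the tiling of $\R^{n+1}$ by unit cubes, which is a countably infinite wedge of $n$-spheres.

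A covering map is injective on all homotopy groups. By Theorem \ref{factorization}, the same is therefore true of $\widetilde{M} \to \Sigma$. $\square$

\end{document}
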